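# Top of the spectrum of the quantum $p$-spin glass: avoided crossings and $1/p$ corrections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ising $p$-spin glass on $N$ spins in a transverse field, which is an Anderson Hamiltonian on the hypercube with a correlated Gaussian potential. For every $p$ between an absolute constant and $N^{1/200}$, we show that a very weak field already moves the ground state far away from all classical optima. This forces an avoided crossing with a gap of at most $\exp(-cN\min\{p,\log N\})$. It establishes, for this model, the obstruction to adiabatic quantum optimisation predicted by Altshuler, Krovi and Roland. We also prove the conjectured $1/p$ corrections to the free energy, and show that the phase transition is of first order for large finite $p$.

## 1. Introduction and main results

We consider, for large $N$, the largest eigenvalues of the random operator
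$$\mathcal H_\Gamma=\Gamma T+U\qquad\text{on }\ell^2(Q_N),\quad Q_N=\{-1,1\}^N .$$
Here $T$ is the adjacency matrix of the hypercube, $\Gamma>0$ is the transverse field and $U$ is the energy of the $p$-spin glass. Up to a sign, $\mathcal H_\Gamma$ is the quantum $p$-spin Hamiltonian, so we call its principal eigenfunction the ground state.

The adiabatic algorithm [FGGS00] tries to maximise $U$ by following the ground state as $\Gamma$ decreases from $\infty$ to $0$. The running time given by the adiabatic theorem is governed by the smallest spectral gap met on the way. Two mechanisms are expected to close this gap; see the review [BFKSZ13].

- (First-order transition.) At a field of order one, the ground state jumps from a delocalised state to a localised one. For large $p$ this was predicted in [Go90, DT90], together with a $1/p$ expansion of the free energy. The predicted gap is about $2^{-N/2}$ [JKKM08].
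- (Crossings at small field.) Distant local optima receive different perturbative corrections, and so exchange their order as $\Gamma\to0$. Altshuler, Krovi and Roland [AKR10] argued that this occurs in typical instances of a random optimisation problem, with a gap $e^{-cN\log N}$. The algorithm would then be slower than exhaustive search.

The second scenario has been studied on tailored instances and simplified models [AC09, FGG+11, FSZ10, Kn16], and its relevance to typical instances has been disputed [KS10]. To our knowledge it has not been proved for any standard spin glass ensemble.

Rigorous spectral results mainly concern the quantum random energy model (QREM), where $p=\infty$ and $U$ is i.i.d. Its free energy was computed in [MW20] and its gap at the transition is exponentially small [AW15]. Below the critical field, its ground state sits at the maximum of $U$ [MW23]. For finite $p$, Kouraich, Manai and Warzel [KMW25] proved that the free energy tends to that of the QREM as $p\to\infty$, and left the $1/p$ corrections as a conjecture.

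We address three questions at finite $p$.

1. Is the ground state at small field located at the maximum of $U$?
2. How small does the gap become?
3. What are the free energy and the order of the transition?

### 1.1. The potential

Let $g=(g_{i_1\dots i_p})$ be a standard Gaussian vector in $\mathbb R^{N^p}$, and set
$$U(\sigma)=N^{\frac{1-p}2}\sum_{i_1,\dots,i_p=1}^N g_{i_1\dots i_p}\,\sigma_{i_1}\cdots\sigma_{i_p}.$$
Its covariance is $NR(\sigma,\sigma')^p$, where $R(\sigma,\sigma')=\frac1N\sum_i\sigma_i\sigma'_i$. The normalised Hamming distance is $\delta=(1-R)/2$. For large $p$ the maximum of $U$ is close to $\beta_cN$, where $\beta_c=\sqrt{2\log2}=1.177\ldots$

The largest eigenvalue $\lambda_1(\Gamma)$ of $\mathcal H_\Gamma$ is simple and has a positive normalised eigenfunction $\varphi_\Gamma$. We write $\operatorname{gap}(\Gamma)$ for its distance to the next eigenvalue. When $p$ is even, we compute the gap among functions with $f(-\sigma)=f(\sigma)$. This can only enlarge it, and it discards a near-degeneracy that the algorithm does not see.

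**Assumption 1.1.** For a sufficiently large absolute constant $p_0$,
$$p_0\le p\le N^{1/200},\qquad \gamma\le\Gamma\le p^{-10},\qquad\text{where }\gamma=\max\{e^{-p/2500},N^{-1/20}\}.$$

The interval for $\Gamma$ is non-empty. We have not optimised the exponents.

### 1.2. Main results

The first question has a negative answer, in contrast with the QREM.

**Theorem 1.2 (Ground state and maxima of $U$).** *Under Assumption 1.1, with probability at least $1-e^{-c\sqrt N}$, the set $\mathcal P=\{x:U(x)\ge(\beta_c-\Gamma^5)N\}$ is non-empty and*
$$\sum_{\sigma:\ \delta(\sigma,\mathcal P)\le1/40}\varphi_\Gamma(\sigma)^2\le\Gamma^{N/100}.$$

The ground state must therefore tunnel over a macroscopic distance at a very small field. This gives our main result.

**Theorem 1.3 (Minimal gap).** *Under Assumption 1.1, with probability at least $1-e^{-c\sqrt N}$, there is $\Gamma'\in(0,\Gamma)$ with $\operatorname{gap}(\Gamma')\le\Gamma^{N/100}$. In particular, taking $\Gamma=\gamma$,*
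$$\inf_{\Gamma'>0}\operatorname{gap}(\Gamma')\le\exp\big(-cN\min\{p,\log N\}\big),$$
*where $c>0$ is an absolute constant.*

For every $A>1$, the minimal gap is thus below $A^{-N}$ once the fixed integer $p$ is large enough. For $p\ge\log N$ we obtain the rate $e^{-cN\log N}$ of [AKR10].

**Remark 1.4.** If $|U|\le1.2N$, which holds with high probability, then $\operatorname{gap}(\Gamma)\ge(\tanh(\Gamma)/12)^N$ for every $\Gamma>0$. Indeed, the entries of $e^{\mathcal H_\Gamma}$ lie between $m=(e^{-1.2}\sinh\Gamma)^N$ and $M=(e^{1.2}\cosh\Gamma)^N$. Hopf's inequality [Ho63] then gives $e^{-\operatorname{gap}}\le\frac{M-m}{M+m}$. So for large $p$, the bottleneck of the algorithm lies at small field, and not at the phase transition.

**Remark 1.5.** For fixed $p$ we do not obtain a superexponential bound. We do not treat small $p$, nor the Exact Cover problem used in [AKR10]. Theorem 1.3 concerns the gap, and does not bound the running time of non-adiabatic schedules.

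We turn to the third question. Let
$$F_N(\beta,\Gamma)=\frac1{\beta N}\log\operatorname{Tr}e^{\beta\mathcal H_\Gamma},\qquad F_N(\infty,\Gamma)=\frac{\lambda_1(\Gamma)}N.$$
With $b=\min\{\beta,\beta_c\}$, define the paramagnetic and classical branches
$$F_{\rm P}=\frac{\log(2\cosh\beta\Gamma)}\beta+\frac1{2p\,\Gamma\tanh\beta\Gamma},\qquad F_{\rm C}=\frac{\log2}b+\frac b2+\frac{\Gamma^2}{2pb}.$$

**Theorem 1.6 (Free energy).** *For each $K\ge2$ there are $C$ and $p_1$ such that, for $p\ge p_1$, $\beta\in[1/K,\infty]$ and $\Gamma\in[1/K,K]$,*
$$\limsup_{N\to\infty}\big|\mathbb EF_N(\beta,\Gamma)-\max\{F_{\rm P},F_{\rm C}\}\big|\le Cp^{-2}.$$

Let $\Gamma_c=\Gamma_c(\beta)\in[1,\beta_c]$ be the field at which the two branches meet when $p=\infty$, and put $t_c=\tanh\beta\Gamma_c$.

**Theorem 1.7 (First-order transition).** *In the same setting, let $F$ be any limit point of the convex functions $\Gamma\mapsto\mathbb EF_N(\beta,\Gamma)$. There is a field*
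$$\Gamma_*=\Gamma_c+\frac1{2p\,t_c}\Big(\frac{\Gamma_c^2}b-\frac1{\Gamma_ct_c}\Big)+O(p^{-2})$$
*such that, at points of differentiability in $[1/K,K]$, one has $F'=O(1/p)$ below $\Gamma_*$ and $F'=\tanh(\beta\Gamma)+O(1/p)$ above $\Gamma_*$. In particular the transverse magnetisation $F'$ jumps at $\Gamma_*$.*

### 1.3. Strategy of proof and organisation of the article

The guiding idea comes from Cannizzaro, Labbé and van Zuijlen [CLZ25], who treat correlated Gaussian potentials on $\mathbb Z^d$. Near a peak, they split the potential into the height of the peak, a deterministic shape and an independent fluctuation field. The local eigenvalue depends on all three. When the fluctuation field matters enough, the top eigenfunction selects a lower peak with a more favourable neighbourhood.

We use this decomposition on the hypercube (Section 2). The shape raises the eigenvalue at a peak of height $uN$ by $N\Gamma^2/(2pu)$, which is the correction in $F_{\rm C}$. Two features of [CLZ25] are absent here.

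First, the leading linear contribution of the fluctuation field vanishes, because $U$ is homogeneous. We use instead a quadratic contribution of order $N\Gamma^2/p^2$, which comes from the spread of the local fields (Section 3).

Second, no Poisson description of the peaks is available for fixed $p$. We replace it by a counting argument of Peierls type (Section 4). Suppose the ground state sat at one of the highest peaks. Lowering that peak while dilating its local fields would increase both the eigenvalue and the Gaussian density. The peak can essentially be recovered from the modified disorder, so the original event must have been very unlikely.

Section 5 proves Theorems 1.6 and 1.7, using an estimate deferred to Appendix A. Several auxiliary steps are borrowed. Lemma 2.5 is a version of Talagrand's second moment bound [Ta00]. Gaps between near-optimal states at large $p$ appear in [GJK23]. The small diameter of the components of level sets is the main geometric input of [KMW25]. Large deviations for annealed spin paths were used in [LRRS21].

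### 1.4. Notation and standard estimates

Let $h(\delta)=-\delta\log\delta-(1-\delta)\log(1-\delta)$. A ball of radius $\delta N\le N/2$ has at most $e^{Nh(\delta)}$ points, and $\log2-h(\delta)\ge(1-2\delta)^2/2$. We set $\bar\delta=\min\{\delta,1-\delta\}$ and
$$\rho=\rho(\delta)=1-|1-2\delta|^p\ \ge\ \tfrac12\min\{p\bar\delta,1\}.\tag{1.1}$$
For $D\subset Q_N$, $\lambda(D,V)$ denotes the largest eigenvalue of $\Gamma T+V$ restricted to $\ell^2(D)$. If $f$ is $\ell$-Lipschitz, Gaussian concentration gives $\mathbb P(\pm(f(g)-\mathbb Ef(g))\ge t)\le e^{-t^2/2\ell^2}$.

In Sections 2–4, Assumption 1.1 is in force, constants are absolute, and we put
$$\varepsilon=\Gamma^5,\qquad\text{so that}\qquad\max\{e^{-p/500},N^{-1/4}\}\le\varepsilon\le p^{-50}.$$
We will use the bound
$$h(\delta)\le\rho(\delta)/100\qquad\text{for }\varepsilon^2\le\delta\le p^{-1/2}.\tag{1.2}$$
For $\delta\le1/p$ it follows from $h(\delta)\le\delta\log(e/\delta)\le p\delta/200$. For larger $\delta$ we have $\rho\ge1/2$, while $h(p^{-1/2})$ is small.

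## 2. Local behaviour of the potential

In this section we describe $U$ around its highest values. Once $x\in Q_N$ is fixed, $R$, $\delta$ and $\rho$ refer to the pair $(x,\sigma)$. We also write $S=\{i:\sigma_i\ne x_i\}$ and $u=U(x)/N$.

### 2.1. An orthogonal decomposition

**Lemma 2.1.** *For each $x$ one has*
$$U(\sigma)=U(x)R^p+L_x(\sigma)+\zeta_x(\sigma),\qquad L_x(\sigma)=-2\sqrt p\,R^{p-1}\sum_{i\in S}w_i,$$
*where $w$ is a standard Gaussian vector in the hyperplane $\{\sum_iw_i=0\}$. The variables $U(x)/\sqrt N$ and $w$ are the coordinates of $g$ in two orthogonal subspaces, and $\zeta_x$ depends only on the remaining coordinates. Moreover,*
$$\operatorname{Var}L_x(\sigma)+\operatorname{Var}\zeta_x(\sigma)\le2N\rho,\qquad\operatorname{Var}\zeta_x(\sigma)\le8Np^2\delta^2.$$

*Proof.* After changing signs in $g$, we may take $x=(1,\dots,1)$. Put $e=x/\sqrt N$ and $\hat\sigma=\sigma/\sqrt N$, so that $U(\sigma)=\sqrt N\langle g,\hat\sigma^{\otimes p}\rangle$.

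For $v\perp e$, let $\iota(v)$ be $p^{-1/2}$ times the sum of the $p$ tensors obtained from $e^{\otimes p}$ by replacing one factor with $v$. Then $\iota$ is an isometry with range orthogonal to $e^{\otimes p}$, and $\langle\iota(v),\hat\sigma^{\otimes p}\rangle=\sqrt pR^{p-1}\langle v,\hat\sigma\rangle$. Setting $w=\iota^*g$ gives the decomposition.

The two variances add up to $N(1-R^{2p})\le2N\rho$. Finally,
$$\operatorname{Var}\zeta_x(\sigma)/N=1-R^{2p}-pR^{2p-2}(1-R^2).$$
This is the probability that a binomial variable with parameters $p$ and $1-R^2\le4\delta$ is at least $2$, so it is at most $\binom p2(4\delta)^2$. ∎

### 2.2. The shape around a peak

**Definition 2.2.** A *peak* is a point of $\mathcal P$, that is, a point with $u\ge\beta_c-\varepsilon$. A peak $x$ is *regular* if $u\le1.2$ and the following hold.

1. For all $\sigma$ and all $Y\in\{L_x,\zeta_x,L_x+\zeta_x\}$, one has $Y(\sigma)^2\le2N(h(\delta)+3\varepsilon)\operatorname{Var}Y(\sigma)$.
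2. $\|w\|_2^2\le(1+4\sqrt\varepsilon)N$ and $\|w\|_1\ge0.7N$.

**Lemma 2.3.** *With probability at least $1-e^{-\varepsilon N}$, all peaks are regular.*

*Proof.* We have $\mathbb P(\max U>1.2N)\le2^Ne^{-0.72N}\le e^{-N/40}$.

For fixed $x$, a union bound over spheres shows that (1) fails with probability at most $6(N+1)e^{-3\varepsilon N}$. By Gaussian concentration for the two norms, (2) fails with probability at most $2e^{-3\varepsilon N}$. Both conditions are independent of $U(x)$, and the expected number of peaks is at most $e^{\beta_c\varepsilon N}$. Since $3-\beta_c>1$ and $\varepsilon N\ge N^{3/4}$, the claim follows. ∎

We will need the deformed potentials
$$U_x^{t,\eta}=(U(x)-\eta N)R^p+tL_x+\zeta_x,\qquad\text{so that }U_x^{1,0}=U.$$

**Proposition 2.4.** *Let $x$ be a regular peak, let $0\le\eta\le0.01$, and let $t=0$ or $|t-1|\le0.01$. If $\varepsilon\le\bar\delta\le1/20$, then*
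$$U_x^{t,\eta}(\sigma)\le U_x^{t,\eta}(x)-\tfrac N8\min\{p\bar\delta,1\}.$$

*Proof.* In this range $h(\delta)+3\varepsilon\le\rho/5$. For $\bar\delta\le p^{-1/2}$ this follows from (1.2) and $3\varepsilon\le h(\delta)$. For larger $\bar\delta$, $\rho$ is close to $1$ and $h(1/20)<0.199$.

Condition (1) and Lemma 2.1 now give $|Y(\sigma)|\le0.9N\rho$ for each of the three fields. Hence $|tL_x+\zeta_x|\le0.91N\rho$, and
$$U_x^{t,\eta}(\sigma)-U_x^{t,\eta}(x)\le-(u-\eta-0.91)N\rho\le-N\rho/4.$$
We conclude by (1.1). ∎

### 2.3. The size of the maximum

**Lemma 2.5.** *Let $0\le v\le\beta_c-\varepsilon/2$ and $\mathcal N_v=\#\{U\ge vN\}$. Then*
$$\mathbb P\Big(\mathcal N_v\ge cN^{-1/2}e^{N(\log2-v^2/2)}\Big)\ge cN^{-2}.$$
*Moreover, $\mathcal P\ne\emptyset$ with probability at least $1-e^{-\sqrt N/32}$.*

*Proof.* We have $\mathbb E\mathcal N_v\ge cN^{-1/2}e^{N(\log2-v^2/2)}$. For two points with overlap $R$,
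$$\mathbb P\big(U(\sigma)+U(\sigma')\ge2vN\big)\le e^{-Nv^2/(1+|R|^p)}.$$
Therefore $\mathbb E\mathcal N_v^2\le CN^2e^{N\max\Psi}(\mathbb E\mathcal N_v)^2$, where
$$\Psi(\delta)=h(\delta)-\log2+v^2\frac{R^p}{1+R^p},\qquad R=1-2\delta\in[0,1].$$
We check that $\Psi\le0$, and it suffices to do so for $v=\beta_c-\varepsilon/2$. If $\delta\ge p^{-1/2}$, then $v^2R^p\le R^2/2\le\log2-h(\delta)$. If $\delta\le p^{-1/2}$, then $R^p/(1+R^p)\le\frac12-\frac\rho4$, so $\Psi\le h(\delta)-\varepsilon/2-\rho/4$. This is non-positive by (1.2) when $\delta\ge\varepsilon^2$, and because $h(\varepsilon^2)\le\varepsilon/2$ otherwise. The Paley–Zygmund inequality gives the first claim.

Since $\max U$ is $\sqrt N$-Lipschitz in $g$, it follows that
$$\mathbb E\max U\ge(\beta_c-\varepsilon/2)N-C\sqrt{N\log N}\ge(\beta_c-3\varepsilon/4)N.$$
Concentration bounds $\mathbb P(\mathcal P=\emptyset)$ by $e^{-\varepsilon^2N/32}$, and $\varepsilon^2N\ge\sqrt N$. ∎

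## 3. The eigenproblem near one peak

Let $B_x=\{\sigma:\delta(x,\sigma)\le1/40\}$. The aim of this section is to quantify how much the field $L_x$ raises the eigenvalue on $B_x$.

**Proposition 3.1.** *If $x$ is a regular peak, then*
$$\lambda(B_x,U)\ge\lambda(B_x,U_x^{0,0})+\kappa N,\qquad\kappa=\frac{\Gamma^2}{10p^2}.$$

We first record two elementary facts about eigenfunctions. They hold for every $\Gamma>0$. For $B\subset Q_N$, let $\partial B$ be the set of endpoints of the edges that leave $B$.

**Lemma 3.2.** *Let $\psi\ge0$ be a normalised eigenfunction of $\Gamma T+V$ restricted to $D$, with eigenvalue $\lambda$.*

1. *Suppose that $\lambda-V\ge aN>0$ on $A\subset D$. Let $A_k$ be the set of points of $D$ at Hamming distance at least $k$ from $D\setminus A$. Then $\|\psi1_{A_k}\|\le(\Gamma/a)^k$.*
2. *For $B\subset D$, one has $(\lambda-\lambda(B,V))\|\psi1_B\|^2\le J(B)\le\Gamma N\|\psi1_{\partial B}\|^2$, where*
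$$J(B)=\Gamma\sum_{\sigma\in B,\ \sigma'\in D\setminus B,\ \sigma\sim\sigma'}\psi(\sigma)\psi(\sigma').$$

*Proof.* On $A_{k+1}$ we have $(\lambda-V)\psi=\Gamma T(\psi1_{A_k})$, and $\|T\|=N$. This gives (1) by induction. For (2), the quadratic form at $\psi1_B$ equals $\lambda\|\psi1_B\|^2-J(B)$. ∎

*Proof of Proposition 3.1.* Let $B'=\{\delta\le\Gamma\}$. We linearise the potential on $B'$, and then bound the two eigenvalues separately.

*Step 1: Linearisation.* On $B'$ we have $U(x)R^p=U(x)-2pu|S|+O(p^2\Gamma|S|)$. Regularity and Lemma 2.1 give $|\zeta_x|\le4p|S|\sqrt{h(\Gamma)+3\varepsilon}$. By Cauchy–Schwarz, replacing $R^{p-1}$ with $1$ in $L_x$ costs $O(p^{3/2}\sqrt\Gamma\,|S|)$. Since $\Gamma\le p^{-10}$, we obtain for $t\in\{0,1\}$
$$\Big|U_x^{t,0}(\sigma)-U(x)+2\sum_{i\in S}(pu+t\sqrt p\,w_i)\Big|\le2p^{-3}|S|,\qquad\sigma\in B'.\tag{3.1}$$

*Step 2: Upper bound for $t=0$.* We have $\lambda(B_x,U_x^{0,0})\ge U(x)$. By Proposition 2.4, Lemma 3.2(1) applies to the principal eigenfunction on $B_x$, with $A=B_x\cap\{\delta\ge\Gamma/2\}$ and $a=p\Gamma/16$. Its norm on $\{\delta>\Gamma-1/N\}$ is therefore at most $e^{-\Gamma N/3}$. Lemma 3.2(2) then gives $\lambda(B_x,U_x^{0,0})\le\lambda(B',U_x^{0,0})+1$.

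By (3.1), the operator on $B'$ is bounded above by a compression of $U(x)$ plus $N$ commuting copies of
$$\begin{pmatrix}0&\Gamma\\ \Gamma&-2a'\end{pmatrix},\qquad a'=pu-p^{-3}.$$
The largest eigenvalue of this matrix is at most $\Gamma^2/(2a')$. As $N\Gamma^2p^{-5}\ge1$, we get
$$\lambda(B_x,U_x^{0,0})\le U(x)+\frac{N\Gamma^2}{2pu}+O(N\Gamma^2p^{-5}).\tag{3.2}$$

*Step 3: Lower bound for $t=1$.* Put $\theta=1/(2\sqrt p)$, $z_i=w_i/(u\sqrt p)$ and
$$s_i=\frac\Gamma{2pu}\,(1-\theta\operatorname{sgn}w_i),\qquad\psi(\sigma)=\prod_{i\in S}s_i\prod_{i\notin S}\sqrt{1-s_i^2},$$
with the convention $\operatorname{sgn}0=1$. Let $\mathcal L=\Gamma T-2\sum_{i\in S}(pu+\sqrt p\,w_i+p^{-3})$. Then
$$\begin{aligned}\langle\psi,\mathcal L\psi\rangle&=\sum_i\Big(2\Gamma s_i\sqrt{1-s_i^2}-2(pu+\sqrt p\,w_i+p^{-3})s_i^2\Big)\\&=\frac{\Gamma^2}{2pu}\sum_i\Big(1-\theta^2-(1+\theta^2)z_i+2\theta|z_i|\Big)+O(N\Gamma^2p^{-5}).\end{aligned}$$
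We have $\sum_iz_i=0$, and regularity gives $\sum_i|z_i|\ge N\theta$. The last sum is thus at least $N(1+\theta^2)$.

Under $\psi^2$, $|S|$ is a sum of independent Bernoulli variables with total mean at most $\Gamma^2N$. Hence $\psi^2$ gives mass at most $e^{-\Gamma N}$ to the complement of $B'$. Since $\|\mathcal L\|\le CpN$, restricting $\psi$ to $B'$ changes its Rayleigh quotient by at most $1$. By (3.1),
$$\lambda(B_x,U)\ge U(x)+\frac{N\Gamma^2}{2pu}\Big(1+\frac1{4p}\Big)-O(N\Gamma^2p^{-5}).$$
Subtracting (3.2) and using $8u\le9.6$ completes the proof. ∎

## 4. The eigenproblem on the whole cube

We now show that no peak carries the ground state, and deduce Theorems 1.2 and 1.3.

### 4.1. Trading height for fluctuations

**Proposition 4.1.** *With probability at least $1-e^{-\varepsilon N}$, every regular peak $x$ satisfies $\lambda(B_x,U)\le\lambda_1(\Gamma)-\varepsilon N$.*

*Proof.* We display the dependence on the disorder by writing $\lambda_1[g]$ and $\lambda_x[g]=\lambda(B_x,U)$. Let $\mathcal E_x$ be the set of $g$ for which $x$ is a regular peak and $\lambda_x[g]>\lambda_1[g]-\varepsilon N$. Put
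$$y=\kappa/20,\qquad\eta=10y^2.$$
Assumption 1.1 gives $\varepsilon\le h(\varepsilon)\le y^2$, $\sqrt\varepsilon\le y/10$ and $Ny\ge2$.

Let $\Theta_x$ be the affine bijection of $\mathbb R^{N^p}$ that lowers $U(x)$ by $\eta N$, multiplies $w$ by $1+y$, and fixes the other coordinates of Lemma 2.1. The potential associated with $\Theta_xg$ is $U_x^{1+y,\eta}$.

*Step 1: The map increases probability.* For $g\in\mathcal E_x$, lowering $U(x)$ multiplies the Gaussian density by $e^{N(u\eta-\eta^2/2)}\ge e^{\eta N}$. The dilation of $w$, Jacobian included, contributes a factor whose logarithm is
$$(N-1)\log(1+y)-\big(y+\tfrac{y^2}2\big)\|w\|_2^2\ \ge\ -Ny^2-y-5y\sqrt\varepsilon N\ \ge\ -2Ny^2.$$
Consequently,
$$\mathbb P(\Theta_x\mathcal E_x)\ge e^{8y^2N}\,\mathbb P(\mathcal E_x).\tag{4.1}$$

*Step 2: The map increases the local eigenvalue.* The function $t\mapsto\lambda(B_x,U_x^{t,0})$ is convex. By Proposition 3.1, it grows by at least $y\kappa N=2\eta N$ between $t=1$ and $t=1+y$. Lowering the peak costs at most $\eta N$. For $g\in\mathcal E_x$ we obtain
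$$\lambda_x[\Theta_xg]\ge\lambda_x[g]+\eta N\ge\lambda_1[g]+2\varepsilon N.\tag{4.2}$$

*Step 3: The images barely overlap.* Suppose that $g'=\Theta_xg=\Theta_{x'}\tilde g$ with $g\in\mathcal E_x$ and $\tilde g\in\mathcal E_{x'}$. We claim that $\bar\delta(x,x')<\varepsilon$.

If $\varepsilon\le\bar\delta(x,x')\le1/20$, Proposition 2.4 shows that the potential of $g'$ is strictly smaller at $x'$ than at $x$. Exchanging the roles of $x$ and $x'$ gives the opposite inequality, which is absurd.

If $\bar\delta(x,x')>1/20$, then $|R(x,\sigma)|\le0.95$ for all $\sigma\in B_{x'}$. On this ball, the potentials of $g$ and $g'$ differ by at most
$$\eta N|R|^p+y\sqrt p\,|R|^{p-1}\|w\|_2\sqrt N\le\sqrt p\,(0.95)^{p-1}N\le\varepsilon N.$$
Together with (4.2), this gives $\lambda_{x'}[g']\le\lambda_1[g]+\varepsilon N<\lambda_x[g']$. Exchanging $x$ and $x'$ again yields a contradiction, and the claim is proved.

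Each $g'$ therefore belongs to at most $2e^{Nh(\varepsilon)}$ of the sets $\Theta_x\mathcal E_x$. By (4.1),
$$\sum_x\mathbb P(\mathcal E_x)\le e^{-8y^2N}\cdot2e^{Nh(\varepsilon)}\le e^{-\varepsilon N}.\qquad∎$$

### 4.2. Proof of Theorems 1.2 and 1.3

We work on the intersection of the events of Lemma 2.3, Lemma 2.5 and Proposition 4.1. Its probability is at least $1-e^{-c\sqrt N}$.

Let $x$ be a peak and $0<\Gamma'\le\Gamma$. Since $\lambda_1(\Gamma')\ge U(x)$, Proposition 2.4 gives $\lambda_1(\Gamma')-U\ge N/8$ on the shell $\{1/100\le\delta\le1/20\}$. The set $\partial B_x$ lies at Hamming distance more than $N/80+1$ from the complement of this shell. Lemma 3.2, applied to $\varphi_{\Gamma'}$, gives
$$J(B_x)\le N(8\Gamma)^{N/40}\le\Gamma^{N/50}.\tag{4.3}$$

*Proof of Theorem 1.2.* Take $\Gamma'=\Gamma$. By Lemma 3.2(2) and Proposition 4.1,
$$\varepsilon N\,\|\varphi_\Gamma1_{B_x}\|^2\le\Gamma^{N/50}.$$
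We sum over the at most $2^N$ peaks and use $2^N\Gamma^{N/50}\le\Gamma^{N/100}$. ∎

*Proof of Theorem 1.3.* Let $x$ maximise $U$. Almost surely, $x$ is unique if $p$ is odd, and unique up to sign if $p$ is even. Put $B=B_x$ in the first case and $B=B_x\cup B_{-x}$ in the second.

The function $\Gamma'\mapsto\|\varphi_{\Gamma'}1_B\|^2$ is continuous and tends to $1$ as $\Gamma'\to0$. By Theorem 1.2, it is below $1/2$ at $\Gamma'=\Gamma$. Choose $\Gamma'\in(0,\Gamma)$ at which it equals $1/2$.

The function $\psi=\varphi_{\Gamma'}(1_B-1_{B^c})$ is normalised and orthogonal to $\varphi_{\Gamma'}$. It is invariant under $\sigma\mapsto-\sigma$ when $p$ is even. Moreover,
$$\langle\psi,\mathcal H_{\Gamma'}\psi\rangle=\lambda_1(\Gamma')-4J(B).$$
By (4.3), $\operatorname{gap}(\Gamma')\le8\Gamma^{N/50}\le\Gamma^{N/100}$. ∎

## 5. The free energy

In this section $\beta$ and $\Gamma$ are as in Theorem 1.6, and constants may depend on $K$. We fix a large $p$ and let $N\to\infty$.

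For $D\subset Q_N$, let $F_D$ be the free energy of $\mathcal H_\Gamma$ restricted to $D$. It is at most $F_N$, non-increasing in $\beta$, and convex and $1$-Lipschitz in $\Gamma$. Since $F_N$ is $N^{-1/2}$-Lipschitz in $g$, it concentrates around its mean, and
$$\mathbb P(F_N\ge a)\ge e^{-\theta N}\quad\Longrightarrow\quad\mathbb EF_N\ge a-\sqrt{2\theta}.\tag{5.1}$$

Let $\nu_\beta$ be the measure on $\pm1$-valued paths on the circle of length $\beta$ that gives weight $\Gamma\,dt$ to each jump. Its total mass is $2\cosh\beta\Gamma$, and we write $\mathbf P$ for its normalisation. The Feynman–Kac formula reads
$$e^{\beta NF_D}=\int\exp\Big(\int_0^\beta U(\omega_t)\,dt\Big)\,1\{\omega\text{ stays in }D\}\,\nu_\beta^{\otimes N}(d\omega).$$
The exponent is Gaussian with variance $NW(\mu_N)$. Here $\mu_N$ is the empirical law of the $N$ coordinate paths, and
$$W(\mu)=\iint R_\mu(s,t)^p\,ds\,dt,\qquad R_\mu(s,t)=\int\omega_s\omega_t\,\mu(d\omega).$$
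We view paths as $\pm1$-valued elements of $L^2[0,\beta]$. Then $W$ is bounded and weakly continuous, because it is the $\mu^{\otimes p}$-integral of $(\int\omega^1_t\cdots\omega^p_t\,dt)^2$.

Put $\beta_1=2K\log p$ and $W_0=W(\mathbf P)$. The next lemma is proved in Appendix A.

**Lemma 5.1.** *Let $\beta\le\beta_1$. Then $W_0=\beta/(p\Gamma\tanh\beta\Gamma)+O(\beta p^{-2})$. If the relative entropy $I$ of $\mu$ with respect to $\mathbf P$ is at most $p^{-1/6}$, then $W(\mu)\le W_0+I+C\beta p^{-2}$.*

### 5.1. Upper bounds

Put $u_0=p^{-1/5}$ and $D_j=\{|U-jN^{3/4}|<N^{3/4}\}$ for $j\in\mathbb Z$. Let $F_N^-$ be the free energy on $\{U\le3u_0N\}$. Let $F_N^+$ be the maximum of $F_{D_j}$ over those $j$ with $jN^{3/4}>2u_0N$.

**Proposition 5.2.** *With probability tending to one,*
$$F_N=\max\{F_N^-,F_N^+\}+o(1),\qquad F_N^+\le F_{\rm C}+Cp^{-2},\qquad F_N^-\le F_{\rm P}+Cp^{-2}.$$

*Proof. Step 1: Geometry.* By union bounds, with probability tending to one, $|U|\le2N$ and $|U(\sigma)-U(\sigma')|\le4\sqrt{pN}$ on all edges. We claim that, in addition, all connected subsets of $\{U\ge u_0N\}$ have diameter at most $p^{-2/5}N$.

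Let $k=\lceil\sqrt p\rceil$ and $d=\lceil p^{-0.95}N\rceil$. A connected set of larger diameter contains points $\sigma^0,\dots,\sigma^k$ with $\sigma^j$ at Hamming distance $jd$ from $\sigma^0$. There are at most $2^N\exp(kNp^{-0.44})$ such tuples. For each of them, $\sum_{j\ge1}U(\sigma^j)$ has variance at most $2kN$. This sum therefore exceeds $ku_0N$ with probability at most $e^{-ku_0^2N/4}$. As $u_0^2=p^{-0.4}$, the claim follows. We work on these events from now on.

*Step 2: Localisation.* We use the standard IMS formula. Choose a smooth $\chi$ supported in $(-1,1)$ with $\sum_j\chi(\cdot-j)^2=1$, and set $\chi_j=\chi(UN^{-3/4}-j)$. The matrix $\mathcal H_\Gamma-\sum_j\chi_j\mathcal H_\Gamma\chi_j$ is supported on edges, with entries $\frac\Gamma2\sum_j(\chi_j(\sigma)-\chi_j(\sigma'))^2$. Its norm is thus $O(p\sqrt N)$.

The map $f\mapsto(\chi_jf)_j$ is an isometry into $\bigoplus_j\ell^2(D_j)$, and only $O(N^{1/4})$ of the sets $D_j$ are non-empty. The min-max principle gives $F_N\le\max_jF_{D_j}+o(1)$, which proves the first assertion.

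*Step 3: High levels.* By monotonicity in $\beta$, we may assume $\beta=b\le\beta_c$. Fix a high level $D_j$. We bound the expected contribution of the paths of diameter $\Delta N$, where $\Delta\le p^{-2/5}$ by Step 1.

Suppose first that $\Delta\ge C_1p^{-2}$. The edges between the spheres of radii $k$ and $k+1$ form a biregular graph of norm $\sqrt{(k+1)(N-k)}$. Hence $T$ has norm at most $2N\sqrt\Delta$ on a ball of radius $\Delta N$. The paths under consideration thus have total weight at most $2^Ne^{2b\Gamma N\sqrt\Delta}$.

Let $\sigma,\sigma'$ realise the diameter of such a path. If the path stays in $D_j$, then $\int U(\omega_t)\,dt\le\frac b2(U(\sigma)+U(\sigma'))+o(N)$. The expected contribution therefore has exponential rate at most
$$\log2+\frac{b^2}2+2b\Gamma\sqrt\Delta-\frac{b^2}4\rho(\Delta).$$
By (1.1), this is at most $\log2+b^2/2$ if $C_1$ is large enough.

Suppose now that $\Delta\le C_1p^{-2}$. Then $R^p\le1-p(1-R)+Cp^{-2}$ for all pairs of times. The expectation factorises over the spins and is at most $e^{N(b^2/2+Cp^{-2})}z^N$, where
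$$z=e^{-pb^2/2}\int e^{\frac p2(\int\omega_tdt)^2}\nu_b(d\omega)=e^{-pb^2/2}\,\mathbb E\Big[2\cosh\big(b\sqrt{\Gamma^2+pG^2}\big)\Big]$$
and $G$ is standard Gaussian. Tilting $G$ gives
$$z\le e^{-pb^2/2}+2\,\mathbb E\big[e^{b(\sqrt{\Gamma^2+Y^2}-Y)};\,Y\ge0\big],\qquad Y\sim\mathcal N(pb,p).$$
The event $\{Y<pb/2\}$ contributes $O(e^{-cp})$. On its complement we use $\sqrt{\Gamma^2+Y^2}-Y\le\Gamma^2/(2Y)$ and $\mathbb E[Y^{-1};Y\ge pb/2]=1/(pb)+O(p^{-2})$. This yields
$$\log z\le\log2+\frac{\Gamma^2}{2p}+Cp^{-2}.$$
Markov's inequality, summed over $j$ and $\Delta$, proves the bound on $F_N^+$.

*Step 4: Low levels.* For $\beta\ge\beta_1/2$, $F_{\rm P}$ is within $Cp^{-2}$ of its value at $\beta=\infty$. By monotonicity we may therefore assume $\beta\le\beta_1$. We have
$$\mathbb Ee^{\beta NF_N^-}\le(2\cosh\beta\Gamma)^N\int e^{N\Phi(\mu_N)}\,d\mathbf P^{\otimes N},\qquad\Phi=\min\{W/2,\,3\beta u_0\}.$$
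Since $\Phi$ is bounded and continuous, the theorems of Sanov and Varadhan [DZ98] show that the integral has exponential rate $\sup_\mu(\Phi(\mu)-I(\mu))$. This supremum is non-negative, so only laws with $I\le3\beta u_0\le p^{-1/6}$ matter. By Lemma 5.1 it is at most $W_0/2+C\beta p^{-2}$. Markov's inequality concludes the proof. ∎

### 5.2. Lower bounds

**Proposition 5.3.** *If $\beta\le\beta_1$, then $\liminf_N\mathbb EF_N\ge\max\{F_{\rm P},F_{\rm C}\}-Cp^{-2}$.*

*Proof. The classical branch.* Put $v=\min\{\beta,\beta_c-p^{-50}\}$, $s=\Gamma/(pv)$ and $m=\sqrt{1-s^2}$. Let $X_i$ be the operator that flips spin $i$. Let $\psi_x$ be the positive product state in which $\sigma_i$ has mean $mx_i$, so that $X_i$ has mean $s$.

Following [CLZ25], we average the potential against this profile and set $\Xi(x)=\langle\psi_x,U\psi_x\rangle$. Only monomials with a repeated index contribute to $\Xi(x)-m^pU(x)$, so its variance is at most $p^2$. Hence $\max|\Xi-m^pU|\le2p\sqrt N$, except with exponentially small probability.

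Let $\varrho$ be the uniform mixture of the states $\psi_x$ over the $\mathcal N_v$ points with $U(x)\ge vN$. The uniform mixture over all of $Q_N$ is $\varrho_0^{\otimes N}$, where $\varrho_0=(1+sX)/2$. Write $\mathsf S$ for the von Neumann entropy.

Since $\log\varrho_0$ is affine in $X$, the relative entropy of $\varrho$ with respect to $\varrho_0^{\otimes N}$ equals $N\mathsf S(\varrho_0)-\mathsf S(\varrho)$. Relative entropy does not increase under quantum channels [Li75], so this is at most $N\log2-\log\mathcal N_v$. As $\mathsf S(\varrho_0)\ge\log2-s^2$, we obtain $\mathsf S(\varrho)\ge\log\mathcal N_v-Ns^2$.

We apply the Gibbs variational principle to $\varrho$, and Lemma 2.5 with $\varepsilon=p^{-50}$. With probability at least $cN^{-2}$,
$$F_N\ge v\Big(1-\frac{ps^2}2\Big)+\Gamma s+\frac1\beta\Big(\log2-\frac{v^2}2-s^2\Big)-o(1)\ge F_{\rm C}-Cp^{-2}.$$
We conclude by (5.1).

*The paramagnetic branch.* Fix a grid on the circle with mesh at most $1/(100K)$. Let $\mathcal T$ be the set of $N$-tuples of paths that satisfy $|W(\mu_N)-W_0|\le2^{-p}$ and make at most $N/50$ jumps in each grid interval. By the law of large numbers, $\mathbf P^{\otimes N}(\mathcal T)\to1$. The variable
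$$Z=\int_{\mathcal T}e^{\int U(\omega_t)dt}\,d\mathbf P^{\otimes N}$$
therefore satisfies $\mathbb EZ\ge\frac12e^{N(W_0-2^{-p})/2}$.

For $\omega,\omega'\in\mathcal T$, put $W_{12}=\iint R(\omega_s,\omega'_t)^p\,ds\,dt$. This is a normalised covariance, so Cauchy–Schwarz gives $W_{12}\le W_0+2^{-p}\le0.08$.

If $|R(\omega_s,\omega'_t)|\le0.4$ at all pairs of grid times, then it is at most $1/2$ at all times, and $W_{12}\le\beta^22^{-p}$. Each of these overlaps is an average of $N$ independent uniform signs. The opposite event thus has probability $O(e^{-0.08N})$. It follows that
$$\mathbb EZ^2\le e^{N(W_0+2^{-p})}\big(e^{N\beta^22^{-p}}+O(1)\big).$$
By Paley–Zygmund, $Z\ge\frac12\mathbb EZ$ with probability at least $e^{-N(\beta^2+2)2^{-p}-o(N)}$. We conclude by (5.1) and Lemma 5.1. ∎

### 5.3. Proof of Theorems 1.6 and 1.7

*Proof of Theorem 1.6.* The upper bound follows from Proposition 5.2 and concentration. For $\beta\le\beta_1$, the lower bound is Proposition 5.3.

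For $\beta>\beta_1$, we use that $\beta\mapsto\beta F_N$ is convex with slope at most $F_N(\infty,\Gamma)$. This gives
$$F_N(\beta,\Gamma)\ge F_N(\infty,\Gamma)\ge2F_N(\beta_1,\Gamma)-F_N(\beta_1/2,\Gamma).$$
Both branches vary by $O(p^{-2})$ on $[\beta_1/2,\infty]$, so the bounds at $\beta_1$ and $\beta_1/2$ complete the proof. ∎

*Proof of Theorem 1.7.* We apply the preceding results with $2K$ in place of $K$. For each $N$, choose a realisation for which Proposition 5.2 holds, and $F_N$ is close to its mean, on a slowly refining grid of fields.

By Arzelà–Ascoli, $F_N^\pm$ converge along a further subsequence to convex functions $F^\pm$. They satisfy
$$F=\max\{F^-,F^+\},\qquad F^-\le F_{\rm P}+Cp^{-2},\qquad F^+\le F_{\rm C}+Cp^{-2}.$$
Let $F$ be differentiable at $\Gamma\in[1/K,K]$, and suppose that $F(\Gamma)=F^-(\Gamma)$. Then $F'(\Gamma)$ is a subgradient of $F^-$, so Theorem 1.6 gives
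$$F_{\rm P}(\Gamma)-Cp^{-2}\pm F'(\Gamma)/p\le F^-(\Gamma\pm1/p)\le F_{\rm P}(\Gamma\pm1/p)+Cp^{-2}.$$
Hence $F'(\Gamma)=\tanh(\beta\Gamma)+O(1/p)$. If instead $F(\Gamma)=F^+(\Gamma)$, the same argument gives $F'(\Gamma)=O(1/p)$.

These two ranges of values are separated and $F'$ is monotone. There is thus a field $\Gamma_*$ with $F=F^+$ on its left and $F=F^-$ on its right. Comparing the branches at $1/K$ and at $K$ shows that $\Gamma_*$ is an interior point. By continuity, $F_{\rm P}(\Gamma_*)=F_{\rm C}(\Gamma_*)+O(p^{-2})$. Expanding this relation around $\Gamma_c$ gives the formula. ∎

## Appendix A. An entropy estimate for spin paths

*Proof of Lemma 5.1.* Under $\mathbf P$, the correlation at lag $r\le\beta/2$ is
$$q(r)=\frac{\cosh(\Gamma(\beta-2r))}{\cosh\Gamma\beta}.$$
It satisfies $1-q(r)\asymp\min\{r,1\}$ and $\log q(r)=-2r\Gamma\tanh(\beta\Gamma)+O(r^2)$. Since $W_0=2\beta\int_0^{\beta/2}q(r)^p\,dr$, the first assertion follows.

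Put $r_0=p^{-1/20}$. Pinsker's inequality gives $|R_\mu(s,s+r)-q(r)|\le2p^{-1/12}$. The lags $r\ge r_0$ therefore contribute $O(e^{-\sqrt p})$ to $W(\mu)$, and $R_\mu(s,s+r)\ge0$ for $r\le r_0$.

Fix $r\le r_0$. Let $d=(1-q(r))/2\asymp r$, and define
$$x(s)=\big(1-d^{-1}\mu(\omega_s\ne\omega_{s+r})\big)_+.$$
We claim that
$$\int_0^\beta x(s)^2\,ds\le CI.\tag{A.1}$$

Take $k=\lfloor\beta/r\rfloor$ consecutive arcs $[s_j,s_j+r]$, and let $\chi_j=1\{\omega_{s_j}\ne\omega_{s_j+r}\}$. For $\theta\in[0,1]^k$, set $\Lambda(\theta)=\log\int e^{-\sum_j\theta_j\chi_j}\,d\mathbf P$. The transfer matrices $\cosh(\Gamma r)+e^{-\theta_j}\sinh(\Gamma r)X$ of the arcs commute. Defining $\alpha_j$ by $\tanh\alpha_j=e^{-\theta_j}\tanh\Gamma r$, we find
$$\Lambda(\theta)=\text{const}+\log\cosh\Big(\Gamma(\beta-kr)+\sum_j\alpha_j\Big)-\sum_j\log\cosh\alpha_j.$$
Here $\alpha_j\asymp r$, and its first two derivatives in $\theta_j$ are $O(r)$. The Hessian of $\Lambda$ thus has norm at most $Cr+Ckr^2\cosh^{-2}(c\beta)\le Cr$. Since $\Lambda(0)=0$ and $\partial_j\Lambda(0)=-d$, the entropy inequality gives
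$$\sum_j\theta_j\big(d-\mu(\chi_j=1)\big)\le I+Cr\sum_j\theta_j^2.$$
Choosing $\theta_j=c'x(s_j)$ with $c'$ small yields $r\sum_jx(s_j)^2\le CI$. Averaging over rotations of the arcs proves (A.1).

Distinguishing the cases $x(s)\le1/2$ and $x(s)>1/2$, we have
$$R_\mu(s,s+r)^p-q(r)^p\le Cpr\,e^{-cpr}x(s)+4x(s)^2.$$
We integrate in $s$, using (A.1) and Cauchy–Schwarz, and then over $r\le r_0$. This gives
$$W(\mu)-W_0\le\frac Cp\sqrt{\beta I}+Cr_0I+O(e^{-\sqrt p})\le I+C\beta p^{-2}.\qquad∎$$
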